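# Geometrization by the Einstein–scalar field flow at the threshold of accelerated expansion

Claude

*Autonomous unpublished manuscript*

**Abstract**

We study the Einstein–scalar field equations in $3+1$ dimensions with the exponential potential that separates accelerated from decelerated expansion. We prove that their long-wavelength limit on any closed three-manifold is the Ricci flow. Given an immortal Ricci flow whose diameter is $O(\sqrt s)$, we then show that the corresponding spacetimes are future causally geodesically complete, and that their rescaled slices converge locally to a Thurston geometry. No symmetry is assumed, and the initial metric need not be close to a locally homogeneous one. All six aspherical Thurston types are covered, including the five that collapse. On flat, Nil, Sol and hyperbolic manifolds, the result applies to every metric whose Ricci flow is nonsingular.

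**Keywords:** Einstein–scalar field equations; Ricci flow; geometrization; future geodesic completeness; relaxation limit; collapse.

# 1 Introduction and main results

A scalar field with an exponential potential is a standard source of power-law expansion in cosmology. The spacetime metric $\mathbf h$ and the field $\phi$ satisfy

$$\mathrm{Ric}_{\mathbf h}=d\phi\otimes d\phi+\mathcal V(\phi)\,\mathbf h,\qquad \Box_{\mathbf h}\phi=\mathcal V'(\phi),\qquad \mathcal V(\phi)=\tfrac12e^{-\lambda\phi}. \tag{1.1}$$

The flat power-law solution has scale factor proportional to $T^{2/\lambda^2}$ in proper time $T$, so its expansion accelerates when $\lambda<\sqrt2$. Throughout the paper we take the threshold value $\lambda=\sqrt2$.

Let $M$ be a closed connected orientable three-manifold, and prescribe smooth data on $M$ with $\phi=0$. For a parameter $\varepsilon>0$, which will be the inverse wavelength, we write

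$$t_0=\varepsilon^{-2},\qquad t=t_0+\sqrt2\,\phi,\qquad \mathbf h=e^{t-t_0}\mathbf g,\qquad \mathbf g=-N^2dt^2+g(t). \tag{1.2}$$

The last form is available as long as the level sets of $\phi$ are compact and $d\phi$ is timelike. With $k=(2N)^{-1}\partial_tg$ and $R$ the scalar curvature of $g$, the constraint equations are

$$\operatorname{div}k=d(\operatorname{tr}k+N^{-1}),\qquad (\operatorname{tr}k+N^{-1})^2=1-R+|k|^2,\qquad N>0. \tag{1.3}$$

Fischer and Moncrief [9] and Anderson [1] asked whether the Einstein evolution of an expanding universe drives its slices to the geometric structures of Thurston. In vacuum, Anderson [1], Reiris [22] and Lott [18] described the long-time behavior under a priori curvature bounds. Global existence with convergence is known near the Milne model [2]. On circle bundles over surfaces of higher genus, global existence for small data has been studied under a $U(1)$ symmetry, beginning with [7].

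For accelerated expansion, global existence is much better understood. Ringström [23] proved future stability of locally homogeneous solutions of (1.1) for $\lambda<\sqrt2$. In that regime distant regions lose causal contact, and the rescaled spatial metric freezes without becoming homogeneous. See Mondal [21] for large data with a positive cosmological constant and the consequences for geometrization. For decelerated expansion, Bernhardt [5] proved stability of the flat solution on $\mathbb T^3$ when $\sqrt2<\lambda<\sqrt3$. He records the case $\lambda=\sqrt2$ as open, even for small perturbations on the torus.

The threshold case also arises in string theory, as a timelike linear dilaton background. There, formal arguments predict that strongly damped time evolution follows the renormalization group flow, which is the Ricci flow at leading order [25, 10]. Homogeneous examples are studied in [3].

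We prove this prediction for (1.1), and we use it to answer the geometrization question for long-wavelength data. Let $g_0$ be a smooth metric on $M$ and let $\bar g(s)$ solve

$$\partial_s\bar g=-2\,\mathrm{Ric}_{\bar g},\qquad \bar g(1)=g_0. \tag{1.4}$$

We consider smooth solutions $(g,k,N)(t_0)$ of (1.3) such that

$$0<\varepsilon\le\varepsilon_0,\qquad d_0:=\|\varepsilon^2g(t_0)-g_0\|_{C^{60}(g_0)}\le\varepsilon_0,\qquad \|k(t_0)\|_{C^{60}(g_0)}\le A. \tag{1.5}$$

The constant $A$ is arbitrary. The first theorem identifies the long-wavelength limit.

**Theorem 1.1.** *Assume that*

- *the solution of* (1.4) *is smooth on* $[1,S]$, *where* $S<\infty$,
- *the initial data satisfy* (1.3) *and* (1.5).

*If $\varepsilon_0=\varepsilon_0(g_0,A,S)$ is sufficiently small, then the development contains a region $[t_0,St_0]\times M$ of the form* (1.2), *and*

$$\sup_{1\le s\le S}\|\varepsilon^2g(s/\varepsilon^2)-\bar g(s)\|_{H^1(g_0)}\le C(\varepsilon^2+d_0). \tag{1.6}$$

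*The same difference tends to zero in $C^{50}$, uniformly in $s$, as $\varepsilon+d_0\to0$.*

For the global result we assume that

$$\bar g(s)\ \text{is smooth for all } s\ge1,\qquad \operatorname{diam}(M,\bar g(s))=O(\sqrt s). \tag{H}$$

By Bamler [4] and Lott [17], $M$ then has one of the following Thurston types. Each model is scaled so that $-2\,\mathrm{Ric}$ has the listed eigenvalues.

| Type of $M$ | Model | Eigenvalues |
|---|---|---|
| $\mathbb R^3$ | $\mathbb R^3$ | $0,\,0,\,0$ |
| Nil | Nil | $\frac13,\,\frac13,\,-\frac13$ |
| Sol | $e^{-2z}dx^2+e^{2z}dy^2+4dz^2$ | $1,\,0,\,0$ |
| $H^2\times\mathbb R$ or $\widetilde{SL_2}$ | $H^2\times\mathbb R$ | $1,\,1,\,0$ |
| $H^3$ | $H^3$ | $1,\,1,\,1$ |

Our main result is the following.

**Theorem 1.2.** *Assume that*

- *the Ricci flow of $g_0$ satisfies* (H),
- *the initial data satisfy* (1.3) *and* (1.5).

*There are $\varepsilon_0,c,C>0$, depending only on $g_0$ and $A$, for which the following hold.*

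(i) *The future of the initial slice in the maximal globally hyperbolic development is $[t_0,\infty)\times M$, with metric* (1.2). *It is future causally geodesically complete.*

(ii) *For all $t\ge t_0$, with norms taken in $g(t)$,*

$$\operatorname{diam}(M,g(t))\le C\sqrt t,\qquad |\mathrm{Rm}|+|k|+|N-1|\le Ct^{-1},$$

$$|\partial_tg+2\,\mathrm{Ric}|\le Ct^{-1}\big(t^{-1}+e^{-(t-t_0)/4}\big).$$

(iii) *At every point, the eigenvalues of $-2t\,\mathrm{Ric}_{g(t)}$ differ from those in the table by at most $C(\varepsilon^2t)^{-c}$. As $t\to\infty$, the pullbacks of $t^{-1}g(t)$ by its exponential maps converge to the model in $C^2$ on balls of a fixed radius, up to rotation and uniformly in the base point.*

Known results on the Ricci flow verify (H) in many cases.

**Theorem 1.3.**

(a) *If $M$ has type $\mathbb R^3$, Nil, Sol or $H^3$, then Theorem 1.2 applies to every $g_0$ whose Ricci flow is immortal.*

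(b) *Every $M$ of one of the six types above carries a nonempty $C^\infty$-open set of initial data for* (1.1) *whose developments are future complete and converge to the model as in Theorem 1.2.*

(c) *For every flat metric $g_{\rm flat}$ on $\mathbb T^3$, the linearly expanding solution $\mathbf g=-dt^2+g_{\rm flat}$ lies in such an open set.*

*Remark* 1.1. Admissible data exist for every $g_0$. Take $g=\varepsilon^{-2}g_0$, let $b$ be the small root of

$$2b^2-(2+R)b+|\mathrm{Ric}|^2-\tfrac14R^2=0,$$

and put $k=-\mathrm{Ric}+bg$ and $N^{-1}=1+\frac12R-2b$. Then $\operatorname{tr}k+N^{-1}=1-\frac12R+b$. The first constraint is the contracted Bianchi identity, and the second is the equation for $b$. Since $b=O(\varepsilon^4)$, condition (1.5) holds with $A=A(g_0)$.

*Remark* 1.2. Smallness of $\varepsilon$ means that the initial curvature radius is large compared with the Hubble radius. It does not restrict the shape $g_0$, which changes by an amount of order one during the evolution. We make no claim about the vacuum equations, or about manifolds with a nontrivial geometric decomposition.

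*Remark* 1.3. For the type $\widetilde{SL_2}$, Lott [17] proves convergence of the Ricci flow along one sequence of times. Proposition 3.1 with $E=0$ gives local convergence along all times, with a polynomial rate for the curvature.

There are two difficulties in the proofs.

The first is that the Einstein equations do not smooth, while the rescaled slices may collapse. We show that $k$ and $\log N$ satisfy a closed system of damped wave equations. The cancellation behind this is the one found by Choquet-Bruhat and Ruggeri [8] for harmonic slicings. We estimate the system with the classical cross-term energy for damped waves, as in [20]. A short relaxation time replaces smallness of the parabolic solution, as it does for viscous fluids in [6]. With volume-averaged norms, this gives Shi-type estimates that depend only on curvature and diameter bounds. As long as these bounds hold, $g(t)$ is a Ricci flow up to an error that is integrable in $\log t$.

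The second difficulty is to recover those bounds. We need stability of the collapsing Ricci flows under perturbations of the equation that have no symmetry. Knopf [14] proved stability within symmetric classes, and Lott [19] controls the non-invariant part of exact flows on torus bundles by averaging. Here we construct, for each geometry, a few functions that measure the distance to the model. They do not see diffeomorphisms or moduli, so their linearized equations are strictly stable. The lack of symmetry is controlled by the size of the collapsing fibers, which decays exponentially in $\log t$.

Section 2 contains the hyperbolic estimates and the proof of Theorem 1.1. Section 3 proves Theorems 1.2 and 1.3. Two lemmas of Riemannian geometry are placed in Appendix A.

**Notations.** Geometric operators refer to the spatial metric under discussion, and $\Delta=\operatorname{tr}\nabla^2$. We identify vectors with one-forms, and symmetric two-tensors with endomorphisms. The mean of $F$ over $M$ is $\operatorname{av}F$. All $L^p$ norms use the volume measure normalized to mass one, and $\|T\|^2=\operatorname{av}|T|^2$. A contraction of $S\otimes T$ is written $S*T$. For (1.1) we use local existence, geometric uniqueness and Cauchy stability as in [24].

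# 2 Proof of Theorem 1.1: Uniform Estimates and the Ricci Flow Limit

Set

$$\psi=\log N,\qquad U=(k,\psi,d\psi),\qquad W=(U,\partial_tU,\nabla U).$$

We also use the normalized variables

$$\tau=\log(t/t_0),\qquad \hat g(\tau)=t^{-1}g(t),\qquad \check g(\tau)=e^{-\tau}\bar g(e^\tau).$$

With $E=\partial_tg+2\,\mathrm{Ric}_g$, we have

$$\partial_\tau\hat g=-2\,\mathrm{Ric}_{\hat g}-\hat g+E, \tag{2.1}$$

and $\check g$ solves the same equation with $E=0$. The central estimate of this section does not involve the injectivity radius.

**Proposition 2.1.** *Given $A_1,K,D>0$, there are $\varepsilon_1,\Lambda>0$ with the following property. Let $\varepsilon\le\varepsilon_1$, and consider a solution of the form* (1.2) *on $[t_0,T)$ such that*

$$|\nabla^jW(t_0)|\le A_1t_0^{-1-j/2},\qquad 0\le j\le56, \tag{2.2}$$

$$|\mathrm{Ric}_{\hat g}|_{\hat g}\le K,\qquad \operatorname{diam}(M,\hat g)\le D\qquad\text{on }[t_0,T). \tag{2.3}$$

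*Then $|W|_g\le\Lambda/t$, and for $0\le j\le52$,*

$$|\nabla^j\mathrm{Ric}_{\hat g}|_{\hat g}\le\Lambda,\qquad |\nabla^jE|_{\hat g}\le\Lambda\big(t^{-1}+e^{-(t-t_0)/4}\big). \tag{2.4}$$

*If $T<\infty$, the solution extends beyond $T$ in the form* (1.2).

Data satisfying (1.5) obey (2.2) with $A_1=A_1(g_0,A)$. Indeed, (1.3) gives $N^{-1}=(1-R+|k|^2)^{1/2}-\operatorname{tr}k$. The time derivatives are then given by (2.5) and (2.6) below, and (2.2) follows by scaling.

*Proof of Theorem 1.1.* Choose $K$ and $D$ so that $\check g$ satisfies (2.3) strictly on $[0,\log S]$. Consider the maximal subinterval on which $\hat g$ exists and satisfies (2.3). By (2.1) and (2.4), integration in $\tau$ shows that $\hat g$ is uniformly equivalent to $g_0$ and bounded in $C^{52}(g_0)$ there.

We compare the two flows by the energy method of Kotschwar [16]. Let $h$, $\Gamma$ and $r$ be the differences of their metrics, connections and Ricci tensors. Use $\check g$ for all norms and operators, and put $a=|h|+|\Gamma|+|r|+\|E\|_{C^2}$. Subtracting the evolution equations gives

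$$|\partial_\tau h|\le Ca,\qquad |\partial_\tau\Gamma|\le C(a+|\nabla r|),\qquad |\partial_\tau r-\Delta r-\operatorname{div}F|\le Ca,$$

where $F^i=(\hat g^{ij}\hat\nabla_j-\check g^{ij}\check\nabla_j)\mathrm{Ric}_{\hat g}$ satisfies $|F|\le C(|h|+|\Gamma|)$. Let $y^2=\|h\|^2+\|\Gamma\|^2+\|r\|^2$. Integrating by parts and absorbing $\|\nabla r\|^2$, we obtain

$$(y^2)'\le Cy^2+Cy\|E\|_{C^2}.$$

Since $y(0)\le Cd_0$ and $\int\|E\|_{C^2}\,d\tau\le C\varepsilon^2$, we have $y\le C(\varepsilon^2+d_0)$.

By interpolation, $h\to0$ in $C^{50}$. Thus (2.3) holds with a margin when $\varepsilon_0$ is small, and Proposition 2.1 continues the solution up to $\tau=\log S$. The bound for $y$ gives (1.6). □

To prove Proposition 2.1, we first derive the equation for $U$. The symbol $Q_j$ denotes any finite sum of terms

$$c(\psi)\,\nabla^{a_1}W*\cdots*\nabla^{a_r}W,\qquad r\ge2,\qquad a_1+\dots+a_r=j,$$

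where $c$ is a universal smooth function. In particular, $\nabla Q_j=Q_{j+1}$.

**Lemma 2.2.** *A solution of the form* (1.2) *satisfies*

$$\partial_tk+k=-N\,\mathrm{Ric}+\nabla^2N+N\big(2k^2-(\operatorname{tr}k)k\big), \tag{2.5}$$

$$\partial_t\psi=N\operatorname{tr}k+1-N^2, \tag{2.6}$$

$$\partial_t^2U+\partial_tU-N^2\Delta U=Q_0. \tag{2.7}$$

*Proof.* Under the conformal change (1.2), system (1.1) becomes

$$\mathrm{Ric}_{\mathbf g}=\operatorname{Hess}_{\mathbf g}t,\qquad \Box_{\mathbf g}t+|dt|^2_{\mathbf g}=-1. \tag{2.8}$$

Let $n=N^{-1}\partial_t$. The tangential, mixed and normal components of $\operatorname{Hess}_{\mathbf g}t$ are

$$-N^{-1}k,\qquad d(N^{-1}),\qquad n(N^{-1}). \tag{2.9}$$

The scalar equation in (2.8) is therefore (2.6). The tangential and mixed parts of the tensor equation are (2.5) and the first equation of (1.3). Its normal part is

$$\partial_t(\operatorname{tr}k+N^{-1})=\Delta N-N|k|^2. \tag{2.10}$$

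By (2.5),

$$\mathrm{Ric}=-k-\partial_tk+\nabla^2\psi+Q_0. \tag{2.11}$$

As $\dim M=3$, the full curvature tensor is linear in $W$ up to $Q_0$.

By (2.6), $\operatorname{tr}k+N^{-1}=N^{-1}\psi_t+N$. Substitution in (2.10) gives

$$\psi_{tt}+\psi_t-N^2\Delta\psi=(1-N^2)\psi_t+\psi_t^2+N^2(|d\psi|^2-|k|^2).$$

The right side and its differential are both of type $Q_0$. So is the commutator of $d$ with $N^2\Delta$ on $\psi$. This proves (2.7) for $\psi$ and $d\psi$.

For $k$ we use the variation formula

$$\partial_t\mathrm{Ric}=-\Delta_L(Nk)+\mathcal L_Yg,\qquad Y=\operatorname{div}(Nk)-\tfrac12d(N\operatorname{tr}k),$$

where $\Delta_L$ is the Lichnerowicz Laplacian. The first constraint gives

$$Y=\tfrac12d(N\operatorname{tr}k-2\psi)+k(\nabla N)-(\operatorname{tr}k)\,dN.$$

Moreover, $N\operatorname{tr}k-2\psi=\psi_t+(N^2-1-2\psi)$. Hence $\mathcal L_Yg=\nabla^2\psi_t+Q_0$. We also have

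$$\partial_t\nabla^2N=N\nabla^2\psi_t+Q_0,\qquad N\Delta_L(Nk)=N^2\Delta k+Q_0.$$

When (2.5) is differentiated in $t$, the two terms $N\nabla^2\psi_t$ cancel. What remains is (2.7) for $k$. □

Write $U_j=\nabla^jU$ and $\dot U_j=\nabla^j\partial_tU$, and define

$$\mathcal E_j=\operatorname{av}\Big(|\dot U_j|^2+N^2|U_{j+1}|^2+\langle U_j,\dot U_j\rangle+\tfrac12|U_j|^2\Big),\qquad \mathcal D_j=\|\dot U_j\|^2+\|NU_{j+1}\|^2.$$

If $|W|\le1$, then $\mathcal E_j$ is comparable to $\|\nabla^jW\|^2$.

**Lemma 2.3.** *If $|W|\le1$, then for every $j\ge0$ there is a universal constant $C_j$ such that*

$$\frac d{dt}\mathcal E_j+\mathcal D_j\le C_j\|W\|_{L^\infty}\mathcal E_j. \tag{2.12}$$

*Proof.* For a tensor $T$,

$$[\partial_t,\nabla^j]T=\sum_{a=1}^j\nabla^a(Nk)*\nabla^{j-a}T,\qquad [\nabla^j,\Delta]T=\sum_{a=0}^j\nabla^a\mathrm{Rm}*\nabla^{j-a}T.$$

Both $\mathrm{Rm}$ and $\nabla(Nk)$ are linear in $W$ up to $Q_0$. Thus (2.7) gives

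$$\partial_tU_j=\dot U_j+Q_j,\qquad \partial_tU_{j+1}=\nabla\dot U_j+Q_j,\qquad \partial_t\dot U_j+\dot U_j=\operatorname{div}(N^2U_{j+1})+Q_j. \tag{2.13}$$

Differentiate $\mathcal E_j$ and integrate by parts. The terms of (2.13) other than $Q_j$ contribute exactly $-\mathcal D_j$. Hölder's inequality and (A.2) give $\|Q_j\|\le C_j\|W\|_{L^\infty}\|\nabla^jW\|$. The time derivatives of $g$, $N$ and the normalized measure are $O(\|W\|_{L^\infty})$. This proves (2.12). □

*Proof of Proposition 2.1.* Let $K_1=2c_0(K+A_1)$, where $c_0\ge1$ is a numerical constant fixed below. We work on the maximal interval on which $|W|\le K_1/t$. Constants may depend on $A_1,K,D$.

By (A.2) and Young's inequality, for every $\eta>0$,

$$\|U_j\|^2\le\eta t\|U_{j+1}\|^2+C_\eta t^{-j}\|U\|^2.$$

Hence, for any fixed $L$ and all large $t$, we have $Lt^{-1}\mathcal E_j\le\mathcal D_j+C_Lt^{-3-j}$. Taking $L=C_jK_1+j+3$ in (2.12) gives

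$$\frac d{dt}\mathcal E_j+\frac{j+3}t\,\mathcal E_j\le Ct^{-3-j},\qquad j\le56,$$

once $t_0$ is large. With (2.2), this yields $\mathcal E_j\le Ct^{-2-j}$. The Sobolev inequality (A.1) for $\hat g$ then gives

$$|\nabla^jW|\le Ct^{-1-j/2},\qquad j\le54. \tag{2.15}$$

For $j\le52$, the right side of the last equation in (2.13) is now $O(t^{-2-j/2})$. Integrating that equation at each point of $M$, we find

$$|\dot U_j|\le A_1t_0^{-1-j/2}e^{-(t-t_0)/2}+Ct^{-2-j/2}. \tag{2.16}$$

We can now improve the bound on $W$. By (2.15), $d\psi$ and $\nabla U$ are $O(t^{-3/2})$. By (2.16), $t|\partial_tU|\le A_1+C/t$. Finally, (2.11) and (2.6) give

$$k=-\mathrm{Ric}-\partial_tk+O(t^{-2}),\qquad 2\psi=\operatorname{tr}k-\psi_t+O(t^{-2}).$$

Therefore $t|W|\le c_0(K+A_1)+Ct^{-1/2}$ for a numerical $c_0$. This is less than $K_1$ when $t_0$ is large, so all the estimates hold on $[t_0,T)$. Since $E=-2\partial_tk+2\nabla^2\psi+Q_0$, they imply (2.4).

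If $T<\infty$, then (2.12) bounds $\mathcal E_j$ on $[t_0,T)$ for every $j$. Hence $(g,k,N)$ converges smoothly to a solution of (1.3) as $t\to T$. In the local development of these data, $dt$ is timelike near the initial slice. This extends the solution in the form (1.2). □

# 3 Proof of Theorems 1.2 and 1.3: Global Existence and Asymptotic Geometry

We use two results on the Ricci flow. Bamler [4, Corollary 1.2] proved that an immortal flow on a closed three-manifold has $|\mathrm{Rm}|\le C/s$. With Shi's estimates, every derivative of the curvature of $\check g$ is then bounded. Under (H), Lott [17, Theorem 1.2] proved that there are $\tau_i\to\infty$ with the following properties.

- The lifts of $\check g(\tau_i)$ to the universal cover converge smoothly, in the pointed sense, to the model.
- The spaces $(M,\check g(\tau_i))$ converge in the Gromov–Hausdorff sense. The limit is a point for $\mathbb R^3$ and Nil, a circle or an interval for Sol, and a two-dimensional orbifold for $H^2\times\mathbb R$ and $\widetilde{SL_2}$.

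Our hypotheses lift to finite regular covers. By uniqueness, the solution (1.2) on such a cover descends to $M$. We may therefore assume that $M$ is one of the four kinds of manifold below.

For a metric on $M$, let $P=-2\,\mathrm{Ric}$, viewed as an endomorphism. We define a *defect* $Z$ and a *fiber size* $\rho$ as follows.

**(I)** $M$ is hyperbolic. Put $Z=P-I$ and $\rho=0$.

**(II)** $M$ is a circle bundle over $\mathbb T^2$. Put $\rho=\operatorname{diam}M$. Put $Z=0$ if $M=\mathbb T^3$, and $Z=\operatorname{tr}P-\frac13$ otherwise.

**(III)** $M$ is a circle bundle over an orientable surface $\Sigma$ of genus at least two. Suppose that a smooth nowhere vanishing vector field $V$ is given, with $\exp_xV(x)=x$ for all $x$. Put

$$\rho=\max|V|,\quad X=V/\|V\|,\quad f=|X|^2-1,\quad \omega=*(X\wedge dX),\quad p=\operatorname{tr}P-2,\quad Z=(2f,\omega,p).$$

**(IV)** $M$ is a torus bundle with Anosov monodromy, so $b_1(M)=1$. Let $\alpha$ be a harmonic one-form with $\|\alpha\|=1$, and suppose that $|\alpha|>\frac12$. The leaves of $\ker\alpha$ are compact, and $\rho$ is the largest of their intrinsic diameters. Let $e_1=\alpha/|\alpha|$. Write the principal curvatures of the leaves as $\frac12H\pm b$, and suppose that $b>\frac14$. The principal directions give an oriented orthonormal frame $(e_1,e_2,e_3)$, unique up to a common sign of $e_2$ and $e_3$. Put

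$$\beta=b-\tfrac12,\qquad \omega=\langle\nabla_{e_1}e_2,e_3\rangle,\qquad Z=(H,\beta,\omega).$$

We call a metric *marked* if these objects are defined, and we set $\zeta=\|Z\|$. A marking with small $\rho$ extends to all $C^{50}$-close metrics, and $\zeta$ and $\rho$ vary continuously. In case (III) this follows from the implicit function theorem, since $|V|$ is below the conjugate radius.

The main estimate concerns families of metrics, now denoted by $g(\tau)$, which satisfy on an interval $[\tau_1,\tau_2]$

$$\partial_\tau g=-2\,\mathrm{Ric}-g+E,\qquad \operatorname{diam}\le D,\qquad |\nabla^j\mathrm{Ric}|\le\Lambda,\qquad |\nabla^jE|\le\delta e^{-(\tau-\tau_1)}\qquad(j\le52). \tag{3.1}$$

**Proposition 3.1.** *Given $D$ and $\Lambda$, there are $\delta_0,c,C>0$ with the following property. Suppose that* (3.1) *holds with $\delta\le\delta_0$, and that $g(\tau_1)$ is marked with $\zeta+\rho\le\delta$. Then $g(\tau)$ is marked on $[\tau_1,\tau_2]$, and*

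$$\zeta+\rho+\sup_M|P-P_*|\le C\delta^{1/2}e^{-c(\tau-\tau_1)}, \tag{3.2}$$

*where $P_*$ is a field of symmetric endomorphisms with the eigenvalues of the model.*

The Ricci flow enters the range of this proposition.

**Proposition 3.2.** *Under* (H), *after passing to a subsequence, the metrics $\check g(\tau_i)$ admit markings with $\zeta+\rho\to0$.*

*Proof of Theorem 1.2.* Set $K=2+\sup|\mathrm{Ric}_{\check g}|$ and $D=2\sup\operatorname{diam}(M,\check g)$. Let $\Lambda$ be given by Proposition 2.1. Fix a small $\delta\le\delta_0(D,\Lambda)$. By Proposition 3.2, choose $\tau_1\ge1$ such that $\zeta+\rho<\delta$ for $\check g(\tau_1)$.

By Theorem 1.1, if $\varepsilon_0$ is small, then $\hat g$ exists on $[0,\tau_1]$ with $|\mathrm{Ric}|<K-1$ and diameter less than $\frac23D$. Moreover, $\hat g(\tau_1)$ is marked with $\zeta+\rho<\delta$.

Continue the solution as long as (2.3) holds. For $\tau\ge1$, (2.4) gives $|\nabla^jE|\le C\varepsilon^2e^{-\tau}$. So (3.1) holds when $\varepsilon_0$ is small, and (3.2) follows. In particular $|\mathrm{Ric}|\le1$ for $\tau\ge\tau_1$. Since $P_*\le I$ for every model,

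$$\partial_\tau\hat g\le C\delta^{1/2}e^{-c(\tau-\tau_1)}\hat g.$$

The diameter is thus at most $\frac23De^{C\delta^{1/2}}\le\frac34D$, by the choice of $\delta$. Both bounds in (2.3) hold with a margin. Proposition 2.1 now shows that the solution is global and satisfies (ii).

The rate in (iii) follows from (3.2). By (2.4), the pullbacks of $\hat g$ by exponential maps are precompact on a fixed ball. Since $\zeta+\rho\to0$, the proofs of Lemmas 3.3–3.6 identify every limit. It has constant curvature in case (I). It has an orthonormal coframe with the structure constants of the model in cases (II) and (IV). It has a parallel unit vector field and scalar curvature $-1$ in case (III). This proves (iii).

Finally, let $\gamma$ be an affinely parametrized future causal geodesic of $\mathbf h$. The conformal change formula gives

$$\ddot t=\operatorname{Hess}_{\mathbf g}t(\dot\gamma,\dot\gamma)-\dot t^2-\tfrac12N^{-2}\mathbf g(\dot\gamma,\dot\gamma).$$

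We have $0\le-\mathbf g(\dot\gamma,\dot\gamma)\le N^2\dot t^2$. By (2.9) and $|W|\le\Lambda/t$, it follows that

$$\ddot t\le\big(Ct^{-1}-\tfrac12\big)\dot t^2\le0.$$

On a bounded parameter interval, $t$ and $\dot t$ are therefore bounded, and $\dot\gamma$ stays in a compact set. So $\gamma$ is future complete and remains in $[t_0,\infty)\times M$. Every point to the future of a Cauchy surface lies on a timelike geodesic that meets the surface. This proves (i). □

*Proof of Theorem 1.3.* In (a), the diameter bound follows from [4, Theorem 1.4(a)] for $H^3$, and from [19, Theorem 1.1] for the other three types. These theorems give convergence of $(M,s^{-1}\bar g(s))$ to a compact space.

For (b), take $g_0$ locally homogeneous. Then (H) holds [17, Remark 1.5]. Use the data of Remark 1.1, with strict inequalities in (1.5). By Cauchy stability, the development of any nearby data contains a slice $\{\phi=0\}$ on which (1.5) holds.

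For (c), take $A_1=1$, $K=2$ and $D=1$, and fix $\Lambda$ and $\delta$ as in the preceding proof. Choose $\varepsilon$ small, with $\varepsilon\operatorname{diam}g_{\rm flat}<\delta$. The flat solution has $W=0$. By Cauchy stability, nearby solutions satisfy (2.2), satisfy (2.3) with a margin for $0\le\tau\le1$, and have $\rho<\delta$ at $\tau=1$. The preceding proof applies with $\tau_1=1$. □

We turn to Proposition 3.1. In the next four lemmas, (3.1) holds, the metric is marked, and $\zeta+\rho+\delta$ is less than a small constant $\delta_1(D,\Lambda)$. Constants depend only on $D$ and $\Lambda$.

By Lemmas A.1 and A.2, the defects, frames and other tensors constructed below are bounded in $C^{40}$. So (A.3) applies to them. It gives $\|Z\|_{C^8}\le C\zeta^{3/4}$. It also shows that any such tensor which is $O(\rho)$ pointwise is $O(\rho^{3/4})$ in $C^8$. No more than eight derivatives will fall on these quantities. Put

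$$\mathcal R=\zeta^{3/2}+\rho^{3/4}+\delta e^{-(\tau-\tau_1)}.$$

We write $F\approx G$ if $|F-G|\le C\mathcal R$. We call a tensor *small* if it is $O(\zeta^{3/4}+\rho^{3/4})$, together with the spatial derivatives that we use. A product of two small tensors is $\approx0$.

In each case we prove that

$$P-P_*\ \text{is small},\qquad \frac12\frac d{d\tau}\zeta^2\le-c\zeta^2+C\zeta\mathcal R,\qquad e^{\tau/4}\rho\ \text{is nonincreasing}. \tag{3.3}$$

Once the first assertion is known, the variation of the normalized measure contributes only $O(\zeta\mathcal R)$ to the second, because $\operatorname{tr}P_*$ is constant.

The evolution equation of the Ricci tensor in dimension three [13] gives

$$\partial_\tau P\approx\Delta P+P-\Phi(P),\qquad \partial_\tau\operatorname{tr}P\approx\Delta\operatorname{tr}P+\operatorname{tr}P-|P|^2. \tag{3.4}$$

Here, if $P=\operatorname{diag}(p_1,p_2,p_3)$, then $\Phi(P)$ is diagonal. Its first entry is $\frac12\big(p_1(p_2+p_3)+(p_2-p_3)^2\big)$, and the others follow by permutation.

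**Lemma 3.3.** *The assertions* (3.3) *hold in case* (I).

*Proof.* Take $P_*=I$. Let $Z^0$ be the trace-free part of $Z$. Linearizing (3.4) gives

$$\partial_\tau\operatorname{tr}Z\approx\Delta\operatorname{tr}Z-\operatorname{tr}Z,\qquad \partial_\tau Z^0\approx\Delta Z^0+\tfrac12Z^0.$$

Following Koiso [15], expand $\operatorname{av}|\nabla_iZ^0_{jl}-\nabla_jZ^0_{il}|^2\ge0$ and integrate the cross term by parts. The sectional curvatures are $-\frac14+O(\zeta^{3/4})$, so

$$\|\nabla Z^0\|^2\ge\|\operatorname{div}Z^0\|^2+\big(\tfrac34-C\zeta^{3/4}\big)\|Z^0\|^2.$$

Since $\frac34>\frac12$, the energy inequality follows. □

**Lemma 3.4.** *The assertions* (3.3) *hold in case* (II).

*Proof.* Since $b_1(M)\ge2$, there are $L^2$-orthonormal harmonic one-forms $\alpha_1,\alpha_2$. Their derivatives are bounded by Lemma A.1. A function with bounded gradient differs from its mean by $O(\rho)$. Hence $\langle\alpha_a,\alpha_b\rangle=\delta_{ab}+O(\rho)$ pointwise.

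Apply the Gram–Schmidt process to obtain $e^a=\alpha_a+O(\rho)$, and set $e^3=*(e^1\wedge e^2)$. For $a=1,2$ we have $de^a\approx0$ and $d{*e^a}\approx0$. These imply $e^a\wedge de^3\approx0$. Replacing the remaining coefficient of $de^3$ by its mean $\kappa$, we find

$$de^1\approx0,\qquad de^2\approx0,\qquad de^3\approx\kappa\,e^1\wedge e^2.$$

The errors here are $O(\rho^{3/4})$, together with their derivatives. These are the structure equations of the Heisenberg group, so

$$P=\kappa^2\operatorname{diag}(1,1,-1)+O(\rho^{3/4}).$$

If $M=\mathbb T^3$, a third orthonormal harmonic form equals $\pm e^3+O(\rho)$. Then $\kappa=O(\rho^{3/4})$, and $P$ is small.

Otherwise, $\kappa^2=\frac13+Z+O(\rho^{3/4})$, so $P-P_*$ is small. Also $|P|^2\approx3(\operatorname{tr}P)^2$, and (3.4) becomes $\partial_\tau Z\approx\Delta Z-Z$. This gives the energy inequality.

In both cases $\partial_\tau g\le-\frac12g$, which proves the assertion on $\rho$. □

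**Lemma 3.5.** *The assertions* (3.3) *hold in case* (III).

*Proof.* By Lemma A.2, $\mathcal L_Xg=O(\rho)$. Thus, up to $O(\rho)$, the tensor $\nabla X$ is determined by $dX$, and $\iota_XdX=-df$. The identity

$$|X|^2dX=X\wedge\iota_XdX+\omega\,{*X}$$

shows that $\nabla X$ is small. By the Ricci identity, $\mathrm{Rm}(\cdot,\cdot)X$ is small as well. So only the sectional curvature of $X^\perp$ survives in $\mathrm{Rm}$, up to small terms. Since $p$ is small, so is $P-P_*$, where $P_*$ is the orthogonal projection onto $X^\perp$.

Taking the trace and the divergence of $\mathcal L_Xg$ gives $\Delta X\approx-\mathrm{Ric}(X)$. With $\Delta_H=dd^*+d^*d$, it follows that

$$PX\approx-\Delta_HX,\qquad P(X,X)\approx\Delta f. \tag{3.5}$$

Lemma A.2 also gives $\partial_\tau V=O(\rho^2)$. Since $|V|$ is comparable to $\rho$ and $PX$ is small, we have $\partial_\tau|V|^2\le-\frac12|V|^2$. This proves the assertion on $\rho$.

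Next we compute the evolution of $Z$. By (3.5),

$$\frac d{d\tau}\log\|V\|^2\approx\operatorname{av}\big(P(X,X)-|X|^2\big)+\tfrac12\operatorname{av}\big(f\,(p-\operatorname{av}p)\big)\approx-1.$$

Hence $\partial_\tau X\approx\frac12X$ for the vector field. For the associated one-form,

$$\partial_\tau X^\flat\approx-\Delta_HX^\flat-\tfrac12X^\flat.$$

Both relations hold with one spatial derivative. They give

$$\partial_\tau f\approx\Delta f. \tag{3.6}$$

Now differentiate $\omega\,d\mathrm{vol}=X^\flat\wedge dX^\flat$. The tensors $\nabla X$ and $\mathrm{Ric}(X)$ are small, so $\Delta_HX\wedge dX\approx0$ and

$$-*(X\wedge\Delta_HdX)=\langle X,\Delta{*dX}\rangle-\mathrm{Ric}(X,*dX)\approx\Delta\omega.$$

Also $\partial_\tau\log d\mathrm{vol}\approx\frac12(p-1)$. Therefore

$$\partial_\tau\omega\approx\Delta\omega-\tfrac12\omega. \tag{3.7}$$

Finally, $|P|^2\approx2+2\langle P_*,P-P_*\rangle\approx2+2p-2P(X,X)$. By (3.4) and (3.5),

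$$\partial_\tau p\approx\Delta p-p+2\Delta f. \tag{3.8}$$

Combining (3.6)–(3.8) with $2\|\nabla p\|\|\nabla f\|\le\|\nabla p\|^2+\|\nabla f\|^2$, we obtain

$$\frac12\frac d{d\tau}\zeta^2\le-3\|\nabla f\|^2-\tfrac12\|\omega\|^2-\|p\|^2+C\zeta\mathcal R.$$

Since $\operatorname{av}f=0$, the Poincaré inequality completes the proof. □

**Lemma 3.6.** *The assertions* (3.3) *hold in case* (IV). *Moreover, $|\alpha|-1$ is small.*

*Proof.* We first describe the metric at a fixed time. The leaves have bounded second fundamental form, and every function on a leaf has a critical point. Hence a function that is bounded in $C^2$ has tangential gradient $O(\rho)$. The same holds on the cover, of degree at most two, on which $e_2$ and $e_3$ are single-valued.

Write $F_s=e_1F$. The equation $\operatorname{div}\alpha=0$ gives $|\alpha|_s=-H|\alpha|$. So $d|\alpha|$ is small, and so is $|\alpha|-1$. Also $de^1=-d\log|\alpha|\wedge e^1=O(\rho)$.

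Introduce the matrices

$$\sigma=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\qquad \sigma'=\begin{pmatrix}0&1\\1&0\end{pmatrix},\qquad J=\begin{pmatrix}0&1\\-1&0\end{pmatrix}.$$

They satisfy $[\sigma,J]=2\sigma'$ and $[\sigma,\sigma']=2J$. The shape operator of the leaves is $B=\frac12HI+b\sigma$. For $i,j\in\{2,3\}$,

$$de^i=S_{ij}\,e^1\wedge e^j+m_i\,e^2\wedge e^3,\qquad S=B+\omega J. \tag{3.9}$$

By Stokes' theorem, $m_i$ has mean zero on each leaf of the cover. Thus $m_i=O(\rho)$.

Up to errors $O(\rho^{3/4})$, the leaves are therefore flat, $B$ is parallel along them, and the normal curves are geodesics. Let $P_T$ be the tangential block of $P$. With errors of the same size, the Gauss, Codazzi and Riccati equations give

$$\begin{aligned}&P_{11}\approx2(H_s+|B|^2),\qquad P_{1i}\approx0,\\ &\tfrac12P_T\approx\nabla_{e_1}B+HB=\tfrac12(H_s+H^2)I+(b_s+Hb)\sigma+2b\omega\sigma'.\end{aligned} \tag{3.10}$$

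So $P-P_*$ is small for $P_*=e^1\otimes e_1$. Dropping quadratic terms, we have

$$P_{11}-1\approx2H_s+4\beta,\qquad \tfrac12P_T\approx\tfrac12H_sI+(\beta_s+\tfrac12H)\sigma+\omega\sigma'. \tag{3.11}$$

We next follow the leaves in time. Since $b_1=1$, we can write $\partial_\tau\alpha=\kappa(\tau)\alpha+dw$ with $\operatorname{av}w=0$. Put $\dot g=\partial_\tau g$. Differentiating $\operatorname{div}\alpha=0$ gives

$$\Delta w=\operatorname{div}\Xi,\qquad \Xi=\dot g(\alpha)-\tfrac12(\operatorname{tr}\dot g)\alpha-\alpha.$$

The form $\Xi$ vanishes if $\dot g$ is replaced by $P_*-I$. Hence $\|dw\|\le\|\Xi\|\le C\delta_1^{3/4}$. By Lemma A.1, $w$ has bounded derivatives and $|w|\le C\delta_1^{1/2}$.

The leaves are carried by the velocity field $-w|\alpha|^{-1}e_1$. Their induced metrics therefore evolve by

$$\dot g_T-2w|\alpha|^{-1}B\le-\tfrac12g_T.$$

This proves the assertion on $\rho$.

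The tangential part of $dw$ is $O(\rho)$, so $\partial_\tau e^1$ is a multiple of $e^1$ up to $O(\rho)$. Differentiating $g=\sum e^l\otimes e^l$ gives

$$\partial_\tau e^1\approx\tfrac12(P_{11}-1)e^1,\qquad \partial_\tau e^i\approx Y_{ij}e^j,\qquad Y=\tfrac12(P_T-I)+\chi J,$$

for a function $\chi$ with bounded derivatives. Differentiate (3.9) in $\tau$ and compare the coefficients of $e^1\wedge e^j$. The result is

$$\partial_\tau S\approx Y_s+[Y,S]-\tfrac12(P_{11}-1)S. \tag{3.12}$$

The matrix $S$ has no $\sigma'$ component. By (3.10), that component of (3.12) reads

$$0\approx(2b\omega)_s+2\omega(b_s+Hb)-2b\chi.$$

Thus $\chi\approx\omega_s$, and likewise $\chi_s\approx\omega_{ss}$. By (3.11), the components of (3.12) along $I$, $\sigma$ and $J$ are

$$\begin{aligned}\partial_\tau H&\approx H_{ss},\\ \partial_\tau\beta&\approx\beta_{ss}+\tfrac12H_s-\tfrac14(2H_s+4\beta)=\beta_{ss}-\beta,\\ \partial_\tau\omega&\approx\chi_s-\omega\approx\omega_{ss}-\omega.\end{aligned}$$

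For each component $F$ of $Z$ we have $F_{ss}\approx\Delta F$. Therefore

$$\frac12\frac d{d\tau}\zeta^2\le-\|\nabla H\|^2-\|\beta\|^2-\|\omega\|^2+C\zeta\mathcal R.$$

Since $H=\operatorname{div}e_1$ has mean zero, the Poincaré inequality completes the proof. □

*Proof of Proposition 3.1.* Consider the maximal interval on which the marking continues and $\zeta+\rho+\delta<\delta_1$. By (3.3), $\rho\le\delta e^{-(\tau-\tau_1)/4}$ there. If $\delta_1$ is small, the term $\zeta^{5/2}$ in (3.3) can be absorbed. Young's inequality then gives

$$\frac d{d\tau}\zeta^2\le-c\zeta^2+C\delta^{3/2}e^{-3(\tau-\tau_1)/8}.$$

After decreasing $c$, we obtain $\zeta+\rho\le C\delta^{3/4}e^{-c(\tau-\tau_1)}$. For small $\delta_0$, this keeps $\zeta+\rho+\delta$ below $\delta_1/2$.

The marking cannot degenerate. In case (III), $|V|$ stays below the conjugate radius, and $\partial_\tau\log|V|$ is bounded. In case (IV), $|\alpha|-1$ and $b-\frac12$ are small. So the interval is all of $[\tau_1,\tau_2]$. Finally, $|P-P_*|\le C(\zeta^{3/4}+\rho^{3/4})$ gives (3.2). □

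*Proof of Proposition 3.2.* The diameters are at most some $D$, so a ball of radius $D$ in the universal cover projects onto $M$. The pointed convergence therefore controls the geometry at every point. This settles cases (I) and (II), and gives $p\to0$ in case (III). Let $\Pi=\pi_1(M)$. For each $i$, it is generated by the set $S_i$ of elements that move the base point by at most $3D$.

*Case* (III). The volumes tend to zero, while the universal covers converge smoothly. Hence $|S_i|\to\infty$. By the Arzelà–Ascoli theorem and the pigeonhole principle, there are $\gamma_i\in\Pi\setminus\{1\}$ whose displacement tends to zero uniformly on bounded sets.

We claim that $\gamma_i$ is central for large $i$. The Margulis lemma [11] states that elements with sufficiently small displacement at one point generate a virtually nilpotent group. It applies to $\gamma_i$ and $s\gamma_is^{-1}$ for every $s\in S_i$. Their images in $\pi_1(\Sigma)$ therefore generate a cyclic group.

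Suppose that the image of $\gamma_i$ is nontrivial. It lies in a unique maximal cyclic subgroup of $\pi_1(\Sigma)$, and this subgroup is malnormal. It must then contain the image of every $s\in S_i$, which is impossible. So $\gamma_i$ lies in the fiber subgroup, which is central.

The displacement of $\gamma_i$ is thus $\Pi$-invariant and tends to zero uniformly. The field $V_i(x)=\exp_x^{-1}(\gamma_ix)$ descends to $M$ and is a marking with $\rho\to0$. The model has $\mathrm{Ric}\le0$. By Lemma A.2 and Bochner's formula,

$$\|\nabla X\|^2=\operatorname{av}\mathrm{Ric}(X,X)+o(1)\le o(1).$$

Since $\|f\|+\|\omega\|\le C\|\nabla X\|$, we have $\zeta\to0$.

*Case* (IV). After passing to a subsequence, the actions of $\Pi$ converge to that of a closed group $G\subset\operatorname{Isom}(\mathrm{Sol})$, and $\mathrm{Sol}/G$ is the Gromov–Hausdorff limit [11]. Thus $G$ is cocompact and $\dim G\ge2$. The group $\mathrm{Sol}=\mathbb R^2\rtimes\mathbb R$ has finite index in its isometry group, so $G\cap\mathrm{Sol}$ is cocompact too.

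A connected two-dimensional subgroup of Sol other than $\mathbb R^2$ is conjugate to $\{x=0\}$ or $\{y=0\}$. Such a subgroup is its own normalizer and is not cocompact. Hence $G$ contains $\mathbb R^2$, as well as an element $s\in\mathrm{Sol}\setminus\mathbb R^2$. The commutators $[s,v]$ with $v\in\mathbb R^2$ fill $\mathbb R^2$. So every element of $\mathbb R^2$ is a limit of commutators in $\Pi$.

Let $\theta_i$ be the primitive of the lifted harmonic form $\alpha_i$ that vanishes at the base point. It is invariant under commutators. By Lemma A.1, a subsequence converges smoothly to an $\mathbb R^2$-invariant harmonic function on Sol. This limit is a multiple of $z$, and its gradient has length one because $\|\alpha_i\|=1$. Therefore the metrics are marked for large $i$, and $Z\to0$ uniformly.

The level sets of $\theta_i$ converge smoothly to the planes $\{z=\mathrm{const}\}$. On bounded parts of them, the orbits of $[\Pi,\Pi]$ become dense. Consequently, in any leaf in $M$, the intrinsic unit ball about a point is contained in the concentric ball of radius $o(1)$. As the leaves are connected, $\rho\to0$. □

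# A Auxiliary lemmas

The first lemma collects inequalities whose constants are unaffected by collapse.

**Lemma A.1** ([12], [13, Section 12]). *Let $M$ be a closed connected three-manifold with $|\mathrm{Ric}|\le K$ and diameter at most $D$. For functions $F$ and tensors $T$,*

$$\|F-\operatorname{av}F\|\le C\|\nabla F\|,\qquad \|T\|_{L^\infty}\le C\sum_{j\le2}\|\nabla^jT\|, \tag{A.1}$$

*where $C=C(K,D)$. For $0\le a\le j$, with constants independent of the metric,*

$$\|\nabla^aT\|_{L^{2j/a}}\le C\|T\|_{L^\infty}^{1-a/j}\|\nabla^jT\|^{a/j},\qquad \|\nabla^aT\|\le C\|T\|^{1-a/j}\|\nabla^jT\|^{a/j}. \tag{A.2}$$

*Consequently, if $\|T\|_{C^{40}}\le L$, then*

$$\|T\|_{C^8}\le C(K,D,L)\,\|T\|^{3/4}. \tag{A.3}$$

*If the curvature is bounded in $C^j$, then every one-form $\alpha$ satisfies*

$$\|\alpha\|_{H^{j+1}}\le C\big(\|\alpha\|+\|d\alpha\|_{H^j}+\|\operatorname{div}\alpha\|_{H^j}\big).$$

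*Proof.* Gallot's isoperimetric inequality [12] gives the Poincaré inequality and the embeddings $W^{1,2}\subset L^6$ and $W^{1,6}\subset L^\infty$ for the normalized measure, with constants depending only on $K$ and $D$. Kato's inequality then gives (A.1). The inequalities (A.2) are Hamilton's, and they are unchanged by normalization of the measure.

To obtain (A.3), apply (A.1) to $\nabla^lT$ for $l\le8$, and use (A.2) with $a\le10$ and $j=40$. The last estimate follows by induction from $\Delta\alpha=\mathrm{Ric}(\alpha)-\Delta_H\alpha$, commuting derivatives and integrating by parts. □

The second lemma is a quantitative form of the fact that short geodesic loops generate almost isometries.

**Lemma A.2.** *Let $g(\tau)$ satisfy* (3.1) *with $\delta\le1$. Let $V(\tau)$ be a smooth family of nowhere vanishing vector fields with $\exp_xV(x)=x$. If $\rho=\max|V|$ is sufficiently small, then $X=V/\|V\|$ satisfies*

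$$\|V\|\ge c\rho,\qquad \|X\|_{C^{45}}\le C,\qquad |\mathcal L_Xg|\le C\rho,\qquad \|\partial_\tau V\|_{C^8}\le C\rho^2.$$

*Proof.* Fix a time and a point, and let $\pi$ be the exponential map there, restricted to a ball of fixed small radius. Pull back $g(\tau)$ and $V(\tau)$ by this fixed map. At the chosen time, the components of the metric and of its time derivative are bounded in $C^{50}$.

On a smaller ball define $F(y)=\exp_yV(y)$. Then $\pi\circ F=\pi$. Since $\pi$ is a local diffeomorphism, $F$ is an isometry and does not depend on $\tau$. As an isometry, it satisfies

$$\partial_i\partial_jF^l=\Gamma^m_{ij}\,\partial_mF^l-\Gamma^l_{ab}(F)\,\partial_iF^a\,\partial_jF^b.$$

Put $G(y)=F(y)-y$. Then $|G|\le C\rho$ and $|\partial^2G|\le C(|G|+|\partial G|)$. Gronwall's inequality and Taylor's formula on segments of length $r$ give

$$r|\partial G|\le C\rho+Cr^2(\rho+|\partial G|).$$

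A fixed small $r$ yields $|\partial G|\le C\rho$. Differentiating the equation for $F$ then gives $\|G\|_{C^{47}}\le C\rho$.

Inverting the exponential map, we have

$$V=G+q(\tau,y,G)(G,G),$$

where $q$ and $\partial_\tau q$ are bounded in $C^{45}$. Hence $\|V\|_{C^{45}}\le C\rho$. Since $G$ is independent of $\tau$, we also get $\|\partial_\tau V\|_{C^8}\le C\rho^2$. Expanding $F^*g=g$ gives $\mathcal L_Gg=O(\rho^2)$, and so $\mathcal L_Vg=O(\rho^2)$.

Finally, (A.3) applied to $V/\rho$ gives $1\le C\|V/\rho\|^{3/4}$. Thus $\|V\|\ge c\rho$, and the estimates for $X$ follow. □

# References

[1] M. T. Anderson, On long-time evolution in general relativity and geometrization of 3-manifolds, Comm. Math. Phys. **222** (2001), 533–567.

[2] L. Andersson, V. Moncrief, Einstein spaces as attractors for the Einstein flow, J. Differential Geom. **89** (2011), 1–47.

[3] I. Bakas, D. Orlando, P. M. Petropoulos, Ricci flows and expansion in axion-dilaton cosmology, J. High Energy Phys. (2007), no. 01, 040.

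[4] R. H. Bamler, Long-time behavior of 3-dimensional Ricci flow: introduction, Geom. Topol. **22** (2018), 757–774.

[5] L. Bernhardt, Future stability of solutions of the Einstein-nonlinear scalar field system with decelerated expansion, arXiv:2508.15303.

[6] H. Chen, T. Wang, J. Zhang, H. Zhao, Approximation of the relaxed Euler system at the level of the compressible Navier-Stokes equations, arXiv preprint, October 2026.

[7] Y. Choquet-Bruhat, V. Moncrief, Future global in time Einsteinian spacetimes with U(1) isometry group, Ann. Henri Poincaré **2** (2001), 1007–1064.

[8] Y. Choquet-Bruhat, T. Ruggeri, Hyperbolicity of the 3+1 system of Einstein equations, Comm. Math. Phys. **89** (1983), 269–275.

[9] A. E. Fischer, V. Moncrief, The Einstein flow, the σ-constant and the geometrization of 3-manifolds, Classical Quantum Gravity **16** (1999), L79–L87.

[10] D. Z. Freedman, M. Headrick, A. Lawrence, On closed string tachyon dynamics, Phys. Rev. D **73** (2006), 066015.

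[11] K. Fukaya, T. Yamaguchi, The fundamental groups of almost nonnegatively curved manifolds, Ann. of Math. **136** (1992), 253–333.

[12] S. Gallot, Inégalités isopérimétriques et analytiques sur les variétés riemanniennes, Astérisque **163–164** (1988), 31–91.

[13] R. S. Hamilton, Three-manifolds with positive Ricci curvature, J. Differential Geom. **17** (1982), 255–306.

[14] D. Knopf, Convergence and stability of locally $\mathbb R^N$-invariant solutions of Ricci flow, J. Geom. Anal. **19** (2009), 817–846.

[15] N. Koiso, Non-deformability of Einstein metrics, Osaka J. Math. **15** (1978), 419–433.

[16] B. Kotschwar, An energy approach to the problem of uniqueness for the Ricci flow, Comm. Anal. Geom. **22** (2014), 149–176.

[17] J. Lott, Dimensional reduction and the long-time behavior of Ricci flow, Comment. Math. Helv. **85** (2010), 485–534.

[18] J. Lott, Collapsing in the Einstein flow, Ann. Henri Poincaré **19** (2018), 2245–2296.

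[19] J. Lott, Under Ricci flow, a 3-torus goes flat, arXiv:2608.30027.

[20] A. Matsumura, On the asymptotic behavior of solutions of semi-linear wave equations, Publ. Res. Inst. Math. Sci. **12** (1976), 169–189.

[21] P. Mondal, A large data result for vacuum Einstein's equations, arXiv:2502.11289.

[22] M. Reiris, The ground state and the long-time evolution in the CMC Einstein flow, Ann. Henri Poincaré **10** (2010), 1559–1604.

[23] H. Ringström, Power law inflation, Comm. Math. Phys. **290** (2009), 155–218.

[24] H. Ringström, *The Cauchy Problem in General Relativity*, European Mathematical Society, Zürich, 2009.

[25] C. Schmidhuber, A. A. Tseytlin, On string cosmology and the RG flow in 2d field theory, Nuclear Phys. B **426** (1994), 187–202.
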